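\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,framed,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{obs}[thm]{Observation}
\newtheorem{Def}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Dynamic Edge Coloring with $\Delta+\sqrt{\Delta}\cdot n^{o(1)}$ Colors\\ in Subpolynomial Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fully dynamic $(1+\eps)\Delta$-edge coloring for small $\eps$. The update times of known algorithms are polynomial in $1/\eps$ or worse, so none is subpolynomial for $\Delta+O(\Delta^{1-\mu})$ colors, for any constant $\mu>0$. We remove this polynomial dependence. For every constant $\mu<1/2$ and every $\eps\ge\Delta^{-\mu}$, we maintain a $\lceil(1+\eps)\Delta\rceil$-edge coloring in worst-case update time $2^{O(\sqrt{\log(1/\eps)\log\log n})}\cdot\polylog(n)$, with high probability against an oblivious adversary. The same method maintains $\Delta+\sqrt\Delta\cdot n^{o(1)}$ colors in $n^{o(1)}$ update time. Our main tool is a dynamic \emph{partial} coloring algorithm. It colors most edges, wastes only about $\sqrt\Delta$ colors at each vertex, and makes only polylogarithmically many changes to its set of uncolored edges per update.
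\end{abstract}

\section{Introduction}

By Vizing's theorem, every simple graph of maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors, and one can now be computed in near-linear time \cite{ABB25}. A basic question in dynamic graph algorithms is how close to this bound one can stay while the graph changes.

\begin{framed}
\begin{Def}
A \emph{dynamic edge coloring algorithm} is a data structure with the following operations:
\begin{itemize}[nosep]
\item $\mathtt{init}(n,\Delta)$: creates the empty graph $G$ on $n$ vertices.
\item $\mathtt{update}(uv)$: inserts or deletes the edge $uv$. It is promised that $G$ remains simple and has maximum degree at most $\Delta$.
\end{itemize}
After each operation, the algorithm must explicitly store a proper coloring of the edges of $G$.
\end{Def}
\end{framed}

For a fixed $\eps>0$, the problem with $(1+\eps)\Delta$ colors is well understood. It admits update time $\poly(\log n,1/\eps)$ \cite{DHZ19,Chr23}, and even expected update time $\poly(1/\eps)$ against an oblivious adversary \cite{BCPS24b,GP26}. The most recent of these results, by Ghaffari and Peng \cite{GP26}, holds whenever $\Delta\ge\tilde\Omega(\eps^{-2})$.

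Much less is known when the number of extra colors is polynomially smaller than $\Delta$. At $\eps=\Delta^{-\mu}$, all the above bounds are polynomial in $\Delta$. Bhattacharya, Costa, Panski and Solomon \cite{BCPS24a} pointed out that it is open whether $\Delta+O(\Delta^{1-\mu})$ colors can be maintained in polylogarithmic update time for \emph{any} constant $\mu>0$. To our knowledge, even $n^{o(1)}$ update time was open. There is also a concrete barrier: extending a given partial $(1+\eps)\Delta$-edge coloring to one more edge may require recoloring $\Omega(1/\eps)$ edges \cite{CHL18}.

\smallskip
This leads us to ask: \emph{must the update time of dynamic edge coloring be polynomial in $1/\eps$?} We show that it need not be, for $\eps$ almost as small as $1/\sqrt\Delta$.

\subsection{Our Contributions}

Both of our main theorems hold with high probability (w.h.p.) against an oblivious adversary, over any polynomial number of updates.

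\begin{framed}
\begin{thm}\label{thm:main}
Fix a constant $\mu<1/2$. For every $\Delta$ and every $\eps\in[\Delta^{-\mu},1]$, a $\lceil(1+\eps)\Delta\rceil$-edge coloring can be maintained in worst-case $\mathtt{update}$ time
\[
2^{O(\sqrt{\log(1/\eps)\cdot\log\log n})}\cdot\polylog(n).
\]
In particular, $\Delta+O(\Delta^{1-\mu})$ colors can be maintained in $n^{o(1)}$ $\mathtt{update}$ time.
\end{thm}
\begin{thm}\label{thm:sqrt}
For some $\tau=2^{O(\sqrt{\log\Delta\cdot\log\log n})}\cdot\polylog(n)=n^{o(1)}$, a $(\Delta+\tau\sqrt\Delta)$-edge coloring can be maintained in worst-case $\mathtt{update}$ time $\tau$.
\end{thm}
\noindent In both theorems, the $\mathtt{init}$ time is $O(n\Delta)$ times the $\mathtt{update}$ time.
\end{framed}

For example, take $\Delta=\sqrt n$ and allow $\Delta^{0.51}$ extra colors. Previous update time bounds are $n^{\Omega(1)}$, while ours is $2^{O(\sqrt{\log n\log\log n})}$. This is far below the extension lower bound of \cite{CHL18}, which does not apply because we choose the colorings that we must later extend.

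\paragraph{What remains open.} Our update time is subpolynomial but not polylogarithmic. We therefore answer the question of \cite{BCPS24a} only up to an $n^{o(1)}$ factor, though for every $\mu<1/2$. We do not reach $\Delta+1$ colors, and our analysis needs the adversary to be oblivious.

\subsection{Our Approach in a Nutshell}

Call a pair $(v,\alpha)$ a \emph{hole} if no edge at $v$ has color $\alpha$. In a regular graph, using few colors is the same as leaving few holes.

\medskip\noindent\textbf{Previous approaches.} Algorithms based on alternating paths \cite{DHZ19,Chr23} need these paths to run into holes. Algorithms based on the nibble method \cite{BCPS24b,GP26} need the two endpoints of an edge to share a hole. When holes have density $\eps$, both approaches pay $\poly(1/\eps)$.

\medskip\noindent\textbf{Buffers and stable holes.} We start from the rounding algorithm of Bhattacharya, Kiss, Sidford and Wajc \cite{BKSW24}, which maintains a single matching. It keeps a hierarchy of levels, lets level $j$ buffer a number of changes proportional to $2^j$, and works on a level only when its buffer overflows. We apply this idea to edge coloring, with one spare color serving as the buffer of each level. The resulting algorithm leaves a $1/\poly(t)$ fraction of holes and takes $\poly(t)$ time, where $t=n^{o(1)}$ is a parameter. What matters is that an update changes only $O(\log n)$ \emph{holes}, however many edges it recolors.

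\medskip\noindent\textbf{Filling the holes.} As in \cite{BKSW24}, we then refine this coarse solution level by level. For each color we set aside pools of vertices of geometrically decreasing sizes. In each round, the vertices that still miss the color propose to the next pool along reserved edges. The density of holes falls by a factor $2/\e$ per round, until it is about $1/\sqrt\Delta$. A change to one hole travels along a single chain of proposals, and so affects $O(\log n)$ edges.

These rounds work only if the holes of each color are spread very evenly. For instance, they fail if all holes of some color lie on one side of a bipartite graph. The buffered algorithm depends on its entire history and gives no such guarantee. We obtain the guarantee without analyzing that history. We cut the graph into many cells, run the buffered algorithm in each, and rename the colors of each cell by an independent random permutation. Every color is then assembled from about $\Delta/\poly(t)$ independent pieces, and its holes are evenly spread whatever the cells do.

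\medskip\noindent\textbf{Recursing on the rest.} The edges that remain uncolored form a graph of degree $O(\Delta/t)$, which changes $O(\log^2n)$ times per update. We color it recursively with new colors. The recursion has depth about $\log_t(1/\eps)$, so the update time is $\poly(t)\cdot(\log n)^{O(1+\log_t(1/\eps))}$. Balancing the two factors gives our theorems.

\subsection{Related Work}

Deterministically, $2\Delta-1$ colors can be maintained in $O(\log\Delta)$ time \cite{BCHN18}, and $(1+\eps)\Delta$ colors in $2^{\tilde O(\sqrt{\log n})}$ amortized time for fixed $\eps$ \cite{Chr26}. Haeupler et al.~\cite{HMR26} obtain $(\Delta\log n)^{O(\log(1/\eps))}$ amortized time against an adaptive adversary. For graphs of arboricity $a$, one can maintain $\Delta+O(a)$ colors in polylogarithmic time \cite{BCPS24a,CRV24}. Sadeh and Kaplan \cite{SK26} study the number of recolorings per update.

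We borrow several ideas besides those of \cite{BKSW24}. Cutting a long alternating path and giving the cut edge a spare color appears in \cite{DHZ19,SV19}. The random reduction to bipartite graphs is due to Karloff and Shmoys \cite{KS87}. Our shrinking pools are modeled on the vortices of iterative absorption in design theory \cite{BGK20}. Randomly shifted or permuted palettes are also used in streaming edge coloring \cite{GS24,SB24}.

\subsection{Paper Outline}

Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:simple} gives the buffered algorithm. Section~\ref{sec:partial} states our partial coloring theorem and derives the main results from it. Section~\ref{sec:layer} proves that theorem.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Assumptions and Model.} We work in the word RAM model and store sets in balanced search trees. We assume $\Delta<n$. Uniform reals are represented by $O(\log n)$ random bits, and we ignore the inverse-polynomial error that this introduces. The adversary fixes at most $n^c$ updates in advance, for an arbitrary constant $c$. A statement holds w.h.p.\ if it holds throughout the run with probability at least $1-n^{-c}$.

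\paragraph{Notation.} Let $\Lambda:=\lceil c_1\log n\rceil$, where $c_1$ is sufficiently large in terms of $c$. An event is \emph{negligible} if it has probability $O(2^{-\Lambda})$. We take union bounds over $n^{c+O(1)}$ negligible events without further comment. Throughout, $t$ is an integer with $t\ge c_2\Lambda$, where $c_2$ is a sufficiently large absolute constant. We write $x=y\pm z$ for $|x-y|\le z$.

\paragraph{Known tools.} We use the following three results.

\begin{fact}[Freedman \cite{Fre75}]\label{fact:conc}
Suppose a martingale has increments of absolute value at most $b$, and the sum of their conditional variances is always at most $V$. Then, barring a negligible event, it ends within $O(\sqrt{V\Lambda}+b\Lambda)$ of its initial value. In particular, a sum of independent $[0,b]$-valued variables with mean at most $m$ is within $O(\sqrt{bm\Lambda}+b\Lambda)$ of its mean.
\end{fact}

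\begin{fact}[\cite{BCHN18}]\label{fact:greedy}
A dynamic graph of maximum degree at most $D$ can be edge colored deterministically with $2D-1$ colors in $O(\log D)$ worst-case update time.
\end{fact}

\begin{fact}[\cite{Chr23}, with $\eps=1/\Delta$]\label{fact:low}
A $(\Delta+1)$-edge coloring can be maintained in $\poly(\Delta,\log n)$ worst-case update time w.h.p.
\end{fact}

It will be convenient to work with regular graphs. We prove the next proposition in Appendix~\ref{app:regular}.

\begin{prop}\label{prop:regular}
Let $G$ be a dynamic bipartite graph with fixed sides and maximum degree at most $\Delta$. One can deterministically maintain a simple, bipartite, $\Delta$-regular graph $H\supseteq G$ on a fixed set of $O(n)$ vertices. Each update of $G$ changes at most eight edges of $H$ and takes $O(\log n)$ time.
\end{prop}

\section{A Simple Coloring Algorithm with Stable Holes}\label{sec:simple}

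In this section we use geometrically growing buffers to prove the following.

\begin{thm}\label{thm:simple}
Consider a dynamic bipartite graph with $O(n)$ vertices and maximum degree at most $D$. Algorithm~1 maintains a proper coloring of all its edges with $D+\Lambda$ colors. Each update creates or destroys $O(\Lambda)$ holes and, barring a negligible event, takes $O(D^2\Lambda^3)$ time.
\end{thm}

We use $D$ \emph{main} colors and $\Lambda$ \emph{spare} colors. Let $T_j$ be the matching formed by the $j$-th spare color, and let $T_0$ hold a newly inserted edge until it is colored. Between updates, we keep
\begin{equation}\label{eq:buffers}
|T_j|<2^j\qquad\text{for } j=0,1,\dots,\Lambda.
\end{equation}

Let $uv$ be an edge of some $T_j$, with $u$ on the left side. Both endpoints miss a main color. Let $\alpha$ and $\beta$ be the smallest main colors missing at $u$ and at $v$, respectively. Define $P_{uv}$ to be the maximal path from $v$ whose edges have colors $\alpha,\beta,\alpha,\dots$; it is empty if $v$ misses $\alpha$. This path enters left vertices only through edges of color $\alpha$, so it avoids $u$.

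Let $\ell:=16D^2$. We call $uv\in T_{j-1}$ \emph{blocked} if $P_{uv}$ has at least $\ell$ edges and each of its first $\ell$ edges has an endpoint covered by $T_j$.

\begin{framed}
\noindent\textbf{Algorithm 1: Buffered Coloring.} A deleted edge is simply removed. An inserted edge is placed in $T_0$. Then, for $j=1,2,\dots$, as long as $|T_{j-1}|=2^{j-1}$, perform the following \emph{promotion}.
\begin{enumerate}[nosep]
\item Sample uniformly random edges $uv\in T_{j-1}$ until one is not blocked.
\item If $P_{uv}$ has fewer than $\ell$ edges, let $P:=P_{uv}$. Otherwise, choose among its first $\ell$ edges an edge $f$ with no endpoint covered by $T_j$. Move $f$ to $T_j$, and let $P$ be the part of $P_{uv}$ before $f$.
\item Swap $\alpha$ and $\beta$ on $P$. Remove $uv$ from $T_{j-1}$ and color it $\alpha$.
\end{enumerate}
\end{framed}

The next lemma shows that an overflowing buffer can always be relieved.

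\begin{lem}\label{lem:blocked}
If $|T_{j-1}|=2^{j-1}$ and $|T_j|<2^j$, then fewer than half of the edges of $T_{j-1}$ are blocked.
\end{lem}
\begin{proof}
For each pair of main colors, a vertex lies on at most one maximal path in these two colors. A nonempty such path equals $P_{uv}$ for at most two edges $uv\in T_{j-1}$, since it has two ends and $T_{j-1}$ is a matching. So each vertex lies on the nonempty paths of at most $D^2$ edges of $T_{j-1}$.

The path of a blocked edge contains at least $\ell/2$ vertices covered by $T_j$, and fewer than $2^{j+1}$ vertices are covered by $T_j$. Hence the number of blocked edges is less than $2^{j+1}D^2/(\ell/2)=2^{j-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
After Step 2, $P$ is a maximal path in the colors $\alpha,\beta$, so the swap keeps the coloring proper. After the swap $v$ misses $\alpha$, and so does $u$, because $P$ avoids $u$. Thus Step 3 is valid.

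A promotion restores \eqref{eq:buffers} for $T_{j-1}$ and adds at most one edge to $T_j$. The graph has fewer than $2^\Lambda$ edges, so $T_\Lambda$ never overflows. Thus \eqref{eq:buffers} holds again after at most $\Lambda$ promotions.

The swap does not change which colors appear at an internal vertex of $P$. A promotion therefore changes only $O(1)$ holes, located at the ends of $uv$, $f$ and $P$. Finally, by Lemma~\ref{lem:blocked}, Step 1 draws at most $\Lambda$ samples, barring a negligible event. Testing a sample and performing the swap each take $O(\ell\log n)$ time.
\end{proof}

\section{Partial Coloring: a Path to Fewer Colors}\label{sec:partial}

Algorithm~1 alone is too slow when $D$ is large. We will use it inside a data structure of the following kind.

\begin{framed}
\begin{Def}
A \emph{dynamic partial coloring algorithm} maintains a proper coloring of a subset of the edges. The uncolored edges form its \emph{residual graph}. Its \emph{leakage} is the maximum number of edges that enter or leave the residual graph in one update.
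\end{Def}
\end{framed}

Our main technical result, proved in Section~\ref{sec:layer}, is the following.

\begin{thm}\label{thm:layer}
Let $\Delta\ge t^{26}$. For some integer $k\in[(1-2/t)\Delta,\Delta]$, there is a dynamic partial coloring algorithm for bipartite graphs of maximum degree at most $\Delta$ that uses $k$ colors and satisfies the following w.h.p.
\begin{enumerate}[nosep]
\item The residual graph has maximum degree at most $\Delta-k+t^9\sqrt\Delta$.
\item The leakage is $O(\Lambda^2)$.
\item The worst-case $\mathtt{update}$ time is $O(t^{17})$, and the $\mathtt{init}$ time is $O(n\Delta t^{17})$.
\end{enumerate}
\end{thm}

The leakage here does not grow with $t$. This lets us compose many copies of the algorithm.

\begin{lem}[From partial to complete colorings]\label{lem:tradeoff}
For every $\eps\in(0,1]$, a dynamic graph of maximum degree at most $\Delta$ can be edge colored w.h.p.\ with $(1+\eps)\Delta+O(t^{13}\sqrt\Delta)$ colors. The worst-case $\mathtt{update}$ time is $t^{17}\cdot(\log n)^{O(1+\log_t(1/\eps))}$, and the $\mathtt{init}$ time is $O(n\Delta t^{17})$.
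\end{lem}
\begin{proof}
If $\Delta<t^{26}$, then $\Delta\le t^{13}\sqrt\Delta$ and Fact~\ref{fact:greedy} suffices. So assume $\Delta\ge t^{26}$.

\textbf{Bipartite graphs:} Let $G_0:=G$ and $\Delta_0:=\Delta$. While $\Delta_i\ge\max\{t^{26},\eps\Delta\}$, run Theorem~\ref{thm:layer} on $G_i$ with $k_i$ new colors and independent randomness. Let $G_{i+1}$ be its residual graph, which has maximum degree at most
\[
\Delta_{i+1}:=\Delta_i-k_i+\lfloor t^9\sqrt{\Delta_i}\rfloor\le 3\Delta_i/t.
\]
Color the last graph $G_h$ with new colors by Fact~\ref{fact:greedy}. We pass on the net changes to each $G_{i+1}$ with deletions first, so its degree bound also holds in between. The updates of $G_{i+1}$ do not depend on the randomness of the algorithm that runs on $G_{i+1}$, so they are oblivious.

\textbf{Number of colors:} We have $\Delta_h\le\eps\Delta+\min\{\Delta,t^{26}\}\le\eps\Delta+t^{13}\sqrt\Delta$. By telescoping,
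\[
\sum_{i<h}k_i+2\Delta_h\le\Delta+\Delta_h+\sum_{i<h}t^9\sqrt{\Delta_i}\le(1+\eps)\Delta+O(t^{13}\sqrt\Delta).
\]

\textbf{Running time:} Let $\sigma=O(\Lambda^2)$ be the leakage. One update of $G$ causes at most $\sigma^i$ updates of $G_i$, and $h\le1+\log(1/\eps)/\log(t/3)$. This gives the stated update time. Moreover, $\sigma\le(t/3)^2$ and $(t/3)^h\le\Delta$, so $\sigma^h\le n^2$. Each $G_i$ therefore sees at most $n^{c+2}$ updates, as our union bounds require. All the $G_i$ start empty, and their $\mathtt{init}$ times decrease geometrically.

\textbf{General graphs:} Give each vertex a random string of $J:=\lceil\frac12\log_2\Delta\rceil$ bits. Let $F_i$ consist of the edges whose endpoints' strings first differ in bit $i$. This bit is a fixed bipartition of $F_i$. By Fact~\ref{fact:conc}, w.h.p.\ $F_i$ has maximum degree at most
\[
D_i=\Delta/2^i+O\big(\sqrt{\Lambda\Delta/2^i}\big)\le 2\Delta/2^i,
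\]
and the edges between equal strings form a graph of maximum degree $O(\sqrt\Delta)$. Color the latter graph by Fact~\ref{fact:greedy} and each $F_i$ as above, using disjoint palettes. Every update affects only one of these graphs. The bound on the number of colors follows from $\sum_iD_i\le\Delta+O(\sqrt{\Lambda\Delta})$ and $\sum_i\sqrt{D_i}=O(\sqrt\Delta)$.
\end{proof}

Our main results now follow by choosing $t$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sqrt}]
Apply Lemma~\ref{lem:tradeoff} with $\eps/2$ in place of $\eps$ and with
\[
t:=\left\lceil\max\left\{c_2\Lambda,\ 2^{\sqrt{\log(1/\eps)\log\log n}}\right\}\right\rceil .
\]
Since $\log_t(1/\eps)\cdot\log\log n\le\sqrt{\log(1/\eps)\log\log n}$, the update time is $2^{O(\sqrt{\log(1/\eps)\log\log n})}\cdot\polylog(n)$. Taking $\eps=\Delta^{-1/2}$ proves Theorem~\ref{thm:sqrt}.

For Theorem~\ref{thm:main}, the term $O(t^{13}\sqrt\Delta)$ is at most $\eps\Delta/2$ unless $t^{13}=\Omega(\Delta^{1/2-\mu})$. Since $\log t\le O(\log\log n)+\sqrt{\log\Delta\log\log n}$, this exception forces $\log\Delta=O(\log\log n)$. In that case Fact~\ref{fact:low} maintains $\Delta+1\le\lceil(1+\eps)\Delta\rceil$ colors in polylogarithmic time.
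\end{proof}

\section{The Partial Coloring Algorithm}\label{sec:layer}

In this section we prove Theorem~\ref{thm:layer}. We color the $\Delta$-regular graph $H$ of Proposition~\ref{prop:regular} and restrict the result to $G$. Restricting cannot increase the residual degree or the leakage.

\subsection{Blocks, Cells and Pools}

\noindent\textbf{Parameters.} Set
\[
B:=t^7,\qquad q:=\big\lfloor\sqrt{(1-1/t)\Delta/B}\big\rfloor,\qquad k:=q^2B,\qquad \delta:=t^{-3},\qquad M:=\Delta/t^2,\qquad \xi:=t/q.
\]
Here $\delta$ will be the initial density of holes, and $\xi$ the scale of the random fluctuations. From $\Delta\ge t^{26}$ we get
\begin{equation}\label{eq:params}
q\ge t^9,\qquad (1-2/t)\Delta\le k\le(1-1/t)\Delta,\qquad B\le\Delta/q^2=\xi^2M\le2B.
\end{equation}

\paragraph{Rounds.} Let $a_r:=\delta(2/\e)^{r-1}$, and let $R_1$ be the last index $r$ with $a_r\ge t^3\xi$. Since $\delta\ge t^3\xi\ge1/q$, we have $1\le R_1\le\Lambda$. Let $R:=R_1+\Lambda$. Rounds $1,\dots,R_1$ are the \emph{main rounds}, and rounds $R_1+1,\dots,R$ are the \emph{final rounds}.

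Partition $\Z_q$ into sets $Q_0,Q_1,\dots,Q_R$. Take $|Q_r|=\lceil a_rq\rceil$ for a main round, take $|Q_r|=4t^4$ for a final round, and let $Q_0$ contain the rest. The sets $Q_1,\dots,Q_R$ have total size at most $\delta q/(1-2/\e)+\Lambda+4t^4\Lambda\le4\delta q$. Writing $p_r:=|Q_r|/q$, we thus have
\begin{equation}\label{eq:pools}
p_0\ge1-4\delta,\qquad p_r=a_r\pm\xi\ \text{ in main rounds},\qquad p_r=4t^3\xi\ \text{ in final rounds},
\end{equation}
and $p_r\ge t^3\xi$ for all $r\ge1$.

\paragraph{Blocks and cells.} Divide the $k$ colors into $q^2$ \emph{blocks} of $B$ colors, indexed by $j=(j_1,j_2)\in\Z_q^2$. At initialization, each vertex $v$ independently draws a uniformly random \emph{class} $(f_v,g_v)\in\Z_q^2$. The \emph{position} of $v$ in block $j$ is $f_v-j_1$ if $v$ is a left vertex, and $f_v-j_2$ if it is a right vertex.

A \emph{cell} is a pair consisting of a left class $(f,g)$ and a right class $(f',g')$. Its position is $p:=g-g'$, and it \emph{belongs to} block $(f-p,f'-p)$. It is a \emph{bulk cell} if $p\in Q_0$.

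\begin{obs}\label{obs:latin}
\begin{enumerate}[label=(\alph*),nosep]
\item Given a left vertex, a right vertex and a position for each, exactly one block gives them these positions.
\item Each vertex takes each position in exactly $q$ blocks.
\item In each block, every left class and every right class lies in exactly one cell of the block. Its vertices have the position of that cell.
\end{enumerate}
\end{obs}
\begin{proof}
Parts (a) and (b) are immediate. For (c), a left class $(f,g)$ and a block $j$ force $p=f-j_1$, and then $f'=j_2+p$ and $g'=g-p$. Similarly, a right class $(f',g')$ forces $p=f'-j_2$, $f=j_1+p$ and $g=g'+p$.
\end{proof}

\subsection{The Algorithm}

\noindent\textbf{Roles.} When an edge enters $H$, it independently draws at most one \emph{role}. With probability $\pi:=(1-\delta/p_0)k/\Delta$ it is a \emph{bulk edge}. For each round $r$ and each of its two directions, with probability $t^{-2}$ it is an \emph{$r$-arc} in that direction. These probabilities sum to at most $(1-1/t)+2R/t^2\le1$.

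\paragraph{Stage 1: coloring the cells.} For each bulk cell, run Algorithm~1 with $D=B-\Lambda$ on the bulk edges between its two classes. This uses $B$ \emph{local} colors. Translate them into the colors of the cell's block by a uniformly random bijection, drawn independently for each cell at initialization. Algorithm~1 never looks at this bijection.

We abort if, after some update, a vertex has degree outside $[B-2t^4,B-\Lambda]$ in one of its bulk cells.

\paragraph{Slots.} A vertex $u$ with position $p$ in block $j$ has $w(p)$ \emph{slots} in that block, where $w(p):=2t^4$ for $p\in Q_0$ and $w(p):=B$ otherwise. The colors of block $j$ that $u$ misses after Stage 1 hold distinct slots, as follows. If $p\notin Q_0$, then $u$ misses all $B$ colors, and they hold the $B$ slots permanently. If $p\in Q_0$, a color takes the first vacant slot when it becomes missing, and keeps it while it remains missing.

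Let $W:=\{(p,i):p\in\Z_q,\ 1\le i\le w(p)\}$. By \eqref{eq:pools}, $|W|\le2t^4q+4\delta qB=6t^4q$.

Upon insertion, an $r$-arc from $u$ to $x$ draws a uniformly random \emph{label} $((p,i),p')\in W\times Q_r$ and a uniformly random \emph{key} in $[0,1]$. By Observation~\ref{obs:latin}(a), a unique block gives $u$ position $p$ and $x$ position $p'$. The arc is a \emph{candidate} for the $i$-th slot of $u$ in that block. The \emph{designated $r$-arc} of a slot is its candidate $r$-arc of smallest key, if there is one. Finally, at initialization each vertex draws an independent uniform \emph{rank} in $[0,1]$ for each round.

\paragraph{Stage 2: filling the holes.} For every color, we maintain the outcome of the following process.

\begin{framed}
\noindent\textbf{Algorithm 2: Proposal Rounds for a Color $\alpha$ of Block $j$.} Let the \emph{pool} $P_r$ be the set of vertices whose position in block $j$ lies in $Q_r$. Let $A_1$ be the set of vertices of $P_0$ that miss $\alpha$ after Stage 1. For $r=1,\dots,R$:
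\begin{enumerate}[nosep]
\item Each $u\in A_r$ \emph{proposes} along the designated $r$-arc of the slot that $\alpha$ holds at $u$, if this arc exists. The head of this arc lies in $P_r$.
\item Each vertex of $P_r$ that receives a proposal \emph{accepts} the proposer of smallest rank. Accepted arcs get color $\alpha$.
\item $A_{r+1}$ consists of the vertices of $A_r$ that were not accepted. In a main round, it also contains the vertices of $P_r$ that received no proposal.
\end{enumerate}
\end{framed}

All other edges of $H$ are left uncolored. We first check that this defines a valid partial coloring.

\begin{lem}\label{lem:proper}
The coloring is proper, and no edge receives two colors.
\end{lem}
\begin{proof}
By Observation~\ref{obs:latin}(c), the bulk cells of a block are vertex-disjoint and contain only vertices of $P_0$. So Stage 1 is proper, and all vertices of $A_1\cup P_1\cup\dots\cup P_R$ miss $\alpha$ after it.

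The pools are disjoint, and $A_r\subseteq A_1\cup P_1\cup\dots\cup P_{r-1}$. A vertex that accepts a proposal, or whose proposal is accepted, takes no further part. Hence the accepted arcs of color $\alpha$ form a matching on vertices that missed $\alpha$. Lastly, each arc is a candidate for one slot, and each slot is held by at most one color.
\end{proof}

\subsection{Leakage and Update Time}

The key property of Algorithm~2 is that a change does not branch as it passes through the rounds.

\begin{lem}\label{lem:chain}
Adding a vertex to $A_r$, or removing one, changes at most two accepted arcs of round $r$ and at most one element of $A_{r+1}$.
\end{lem}
\begin{proof}
Removal is the reverse of addition, so suppose we add $u$. If $u$ has no designated arc, it joins $A_{r+1}$ and nothing else changes. Otherwise, let $u$ propose to $x$. If $x$ had no proposal, then $u$ is accepted, and $x$ leaves $A_{r+1}$ if it was there. If $x$ had accepted some $u'$, then exactly one of $u,u'$ is now accepted, and the other joins $A_{r+1}$.
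\end{proof}

\begin{lem}\label{lem:time}
As long as the algorithm does not abort, it has leakage $O(\Lambda^2)$ and, w.h.p., $\mathtt{update}$ time $O(t^{17})$. Its $\mathtt{init}$ time is $O(n\Delta t^{17})$.
\end{lem}
\begin{proof}
An update changes at most eight edges of $H$. We pass those in bulk cells to Algorithm~1, deletions first. By Theorem~\ref{thm:simple}, this takes $O(B^2\Lambda^3)=O(t^{17})$ time and changes $O(\Lambda)$ holes. We apply the net changes to the slots, removals first. Each changed hole adds or removes one vertex of $A_1$ for one color.

The update also changes $O(1)$ designated arcs. If such an arc was or becomes a proposal in round $r$, we treat the change as removing its tail from $A_r$ and adding it again.

By Lemma~\ref{lem:chain}, each of these $O(\Lambda)$ additions and removals changes $O(R)$ proposals and accepted arcs over all later rounds. Each such change takes $O(\log n)$ time if we store the candidates of each slot by key and the proposals to each vertex by rank. Bulk edges of bulk cells are always colored. So the residual graph changes only through the updated edges and the accepted arcs, and the leakage is $O(\Lambda R)=O(\Lambda^2)$.

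To initialize, we draw the $q^4\le\Delta^2/B^2$ bijections and insert the $O(n\Delta)$ edges of $H$, passing the bulk edges to their cells. We then assign the slots and run Algorithm~2 directly.
\end{proof}

\subsection{Bounding the Number of Holes}

Fix a time, and hence a graph $H$. Since the adversary is oblivious, the classes, roles, bijections, labels, keys and ranks present at this time are independent. We expose them in that order. All constants hidden in this subsection are absolute, and all lemmas hold barring negligible events.

By \eqref{eq:params}, $\xi^2M\ge B\ge t^6\Lambda$. So Fact~\ref{fact:conc} has the following consequence.
\begin{center}
$(\star)$\quad A sum of independent $[0,t^6]$-valued variables with mean $O(M)$ is within $O(\xi M)$ of its mean.
\end{center}

A \emph{star} is the set of tails of the $r$-arcs entering a vertex $v$, or the set of heads of the $r$-arcs leaving $v$, for some $v$ and $r$. Stars have expected size $M$. They are the sets on which we need the holes to be evenly spread. Let $d_j(u)$ be the number of bulk edges of $u$ in its cell of block $j$.

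\begin{lem}\label{lem:typical}
The following hold for every block $j$ and every star $S$.
\begin{enumerate}[label=(\alph*),nosep]
\item Every vertex $u$ has $B-2t^4\le d_j(u)\le B-\Lambda$. In particular, the algorithm does not abort.
\item $|S|\le2M$, each class contains at most $t^6$ vertices of $S$, and $|S\cap P_r|=(p_r\pm O(\xi))M$ for $0\le r\le R$.
\item $\sum_{u\in S\cap P_0}(1-d_j(u)/B)=(\delta\pm O(\xi))M$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Condition on the class of $u$. Each of its $\Delta$ edges is counted in $d_j(u)$ independently with probability $\pi/q^2$. So $d_j(u)$ has mean $B-t^4/p_0$ and deviates from it by $O(\sqrt{B\Lambda})\le t^4/2$.

(b) Let $v$ be the vertex that defines $S$. Each neighbor of $v$ independently lies in $S$ with probability $t^{-2}$, and has a uniform class and hence a uniform position. The expected number of vertices of $S$ in a given class is $M/q^2\le2t^5$. Now apply Fact~\ref{fact:conc} and $(\star)$.

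(c) Condition on the roles of the edges of $v$ and on the classes of all vertices on the side of $S$. This determines $S$ and $S_0:=S\cap P_0$, and we may assume that (b) holds for $S$.

For each $w\ne v$ on the side of $v$, let $Y_w$ count the bulk edges from $w$ to $S_0$ that lie in a cell of block $j$. No edge from $v$ to $S$ is bulk, so $\sum_{u\in S_0}d_j(u)=\sum_wY_w$. The variable $Y_w$ depends only on the class of $w$ and the roles of its edges, so the $Y_w$ are independent. By Observation~\ref{obs:latin}(c), all edges counted in $Y_w$ lead to a single class, so $Y_w\le t^6$. Furthermore,
\[
\E\Big[\sum_wY_w/B\Big]=|S_0|\cdot\frac{(\Delta-1)\pi}{q^2B}=|S_0|\,(1-\delta/p_0)\pm1 .
\]
By $(\star)$, the sum in (c) is $|S_0|\,\delta/p_0\pm O(\xi M)$. Now use (b).
\end{proof}

From now on, condition on the classes, on the roles, and on the entire runs of Algorithm~1, and assume the conclusions of Lemma~\ref{lem:typical}. None of this depends on the bijections, labels, keys or ranks. Fix a color $\alpha$ in a block $j$.

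The next lemma is where the bijections are used. It assumes nothing about the local colorings except that they are proper.

\begin{lem}\label{lem:start}
Every star $S$ satisfies $|A_1\cap S|=(\delta\pm O(\xi))M$.
\end{lem}
\begin{proof}
In each bulk cell of block $j$, the local color that is translated to $\alpha$ is uniform, independently of the other cells. So $|A_1\cap S|$ is a sum of independent variables, one per cell, each at most $t^6$ by Lemma~\ref{lem:typical}(b). A vertex $u\in P_0$ misses exactly $B-d_j(u)$ local colors, so it lies in $A_1$ with probability $1-d_j(u)/B$. The claim follows from Lemma~\ref{lem:typical}(c) and $(\star)$.
\end{proof}

Condition on the bijections as well. This fixes the slot that $\alpha$ holds at each vertex that misses it. Let $N_r(u)$ be the set of vertices of $P_r$ to which $u$ has an $r$-arc. By Lemma~\ref{lem:typical}(b) and $p_r\ge t^3\xi$,
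\begin{equation}\label{eq:out}
|N_r(u)|=(p_r\pm O(\xi))M\ge p_rM/2 .
\end{equation}

\begin{lem}\label{lem:uniform}
Up to negligible events, and conditioned on all earlier rounds, each $u\in A_r$ proposes to a uniformly random vertex of $N_r(u)$. These choices and the ranks of round $r$ are mutually independent.
\end{lem}
\begin{proof}
The set $A_r$ is determined by the earlier rounds, which do not involve the labels and keys of $r$-arcs. Each $r$-arc from $u$ to $N_r(u)$ is a candidate for the slot of $\alpha$ at $u$ independently with probability $1/(|W||Q_r|)$, and no other $r$-arc can be a candidate. By \eqref{eq:out}, the expected number of candidates is at least
\[
\frac{p_rM/2}{6t^4q\cdot p_rq}=\frac{\Delta}{12\,t^6q^2}\ge\frac{B}{12\,t^6}\ge\Lambda .
\]
So having no candidate is a negligible event. For the analysis, let $u$ choose a uniform vertex of $N_r(u)$ in that event. Otherwise the designated arc is uniform by symmetry. Different proposers use disjoint sets of arcs, which gives independence.
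\end{proof}

Define the \emph{load} of a vertex $x\in P_r$ to be its expected number of proposals in round $r$:
\[
\lambda_x:=\sum_{u\in A_r:\ x\in N_r(u)}\frac1{|N_r(u)|}.
\]
This sum ranges over the intersection of $A_r$ with a star. We now show that in the main rounds the density of $A_r$ falls geometrically, while its error grows only additively.

\begin{lem}\label{lem:rounds}
There is an absolute constant $K$ such that $|A_r\cap S|=(a_r\pm Kr\xi)M$ for every $r\le R_1+1$ and every star $S$.
\end{lem}
\begin{proof}
We use induction on $r$, with Lemma~\ref{lem:start} as the base case. Assume the claim for some $r\le R_1$, and condition on the rounds before round $r$. Put $\zeta:=\xi/a_r\le t^{-3}$ and $\eta_0:=Kr\zeta$. We may assume $t\ge K^2$, by the choice of $c_2$. Since $r\le t$, this gives $\eta_0^2\le\zeta$. No constant hidden below depends on $K$.

\textbf{Loads:} By \eqref{eq:pools}, \eqref{eq:out} and Lemma~\ref{lem:typical}(b), both $|N_r(u)|$ and $|P_r\cap S|$ equal $(1\pm O(\zeta))a_rM$. By the induction hypothesis, there is thus an $\eta=\eta_0+O(\zeta)\le1/2$ with
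\[
|A_r\cap S|=(1\pm\eta)a_rM\ \text{ for all stars } S,\qquad \lambda_x=1\pm\eta\ \text{ for all } x\in P_r .
\]
Every term of $\lambda_x$ is $O(1/(a_rM))=O(\zeta)$.

\textbf{Expectation:} A vertex $x\in P_r$ receives no proposal with probability
\[
\prod_{u}\big(1-1/|N_r(u)|\big)=\e^{-\lambda_x}\pm O(\zeta),
\]
where the product has the same range as the sum defining $\lambda_x$. Likewise, a proposal to $x$ with rank $\theta$ is accepted with probability $\e^{-\theta\lambda_x}\pm O(\zeta)$. Averaging over $\theta$, it is accepted with probability $\psi(\lambda_x)\pm O(\zeta)$, where $\psi(\lambda):=(1-\e^{-\lambda})/\lambda$ is decreasing.

Let $Z:=|A_{r+1}\cap S|$. It counts the rejected proposers in $S$ and the vertices of $P_r\cap S$ with no proposal. Therefore
\begin{align*}
\frac{\E Z}{a_rM}&\le(1+\eta)\big(1-\psi(1+\eta)\big)+\e^{-1+\eta}+O(\zeta)=\tfrac2\e\cosh\eta+\eta+O(\zeta),\\
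\frac{\E Z}{a_rM}&\ge(1-\eta)\big(1-\psi(1-\eta)\big)+\e^{-1-\eta}-O(\zeta)=\tfrac2\e\cosh\eta-\eta-O(\zeta).
\end{align*}
We have $0\le\cosh\eta-1\le\eta^2=O(\zeta)$ and $a_r\eta=(Kr+O(1))\xi$. Hence
\[
\E Z=\big(a_{r+1}\pm(Kr+O(1))\xi\big)M .
\]

\textbf{Concentration:} Expose the pair (target, rank) of each proposer in turn, starting with the proposers in $S$, and consider the Doob martingale of $Z$. By Lemma~\ref{lem:chain}, changing one pair changes $Z$ by at most $2$. So all increments are bounded by $2$, and the proposers in $S$ contribute at most $4|S|$ to the sum of conditional variances.

Once these proposers are exposed, let $X$ consist of their targets together with $P_r\cap S$. Then $|X|\le|S|$. For any other proposer $u$, all pairs with a target outside $X$ give the same value of $Z$. The increment of $u$ thus has conditional variance at most $4\Pr[u\text{ proposes into }X]$. These bounds sum to at most $4\sum_{x\in X}\lambda_x\le6|S|$.

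The total variance is $O(M)$, so Fact~\ref{fact:conc} gives $Z=\E Z\pm O(\xi M)$. The induction step follows once $K$ exceeds the sum of the hidden constants.
\end{proof}

The final rounds use pools that are large compared to what remains.

\begin{lem}\label{lem:final}
$A_{R+1}=\emptyset$.
\end{lem}
\begin{proof}
In a final round, $A_r\subseteq A_{R_1+1}$. Since $a_{R_1+1}<t^3\xi$, Lemma~\ref{lem:rounds} shows that every star contains at most $(t^3+Kt)\xi M\le\frac32t^3\xi M$ vertices of $A_r$. By \eqref{eq:pools} and \eqref{eq:out}, $|N_r(u)|\ge3t^3\xi M$. So all loads are at most $1/2$.

Each proposer is therefore alone at its target with probability at least $1/2$, whatever happened in earlier rounds. It remains unaccepted through all $\Lambda$ final rounds with probability at most $2^{-\Lambda}$.
\end{proof}

We can now complete the analysis.

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
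The number of colors $k$ is in the required range by \eqref{eq:params}. W.h.p., the above lemmas hold at all times and for all colors. Then the algorithm never aborts, and Lemmas~\ref{lem:proper} and~\ref{lem:time} give properness, the leakage and the running times.

By Lemma~\ref{lem:final}, a vertex $v$ can miss a color only if $v$ lies in the pool of a final round for that color. These pools use $4t^4\Lambda$ positions in total. By Observation~\ref{obs:latin}(b), the number of colors missing at $v$ is thus at most
\[
4t^4\Lambda\cdot qB\le t^5\sqrt{\Delta B}\le t^9\sqrt\Delta .
\]
Since $v$ has degree $\Delta$ in $H$, at most $\Delta-k+t^9\sqrt\Delta$ of its edges are uncolored.
\end{proof}

\appendix
\section{Maintaining a Regular Supergraph}\label{app:regular}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Pad each side of $G$ with isolated vertices until its size is a multiple of $\Delta$, and divide it into groups of $\Delta$ vertices. Add a disjoint copy $G'$ of $G$ with the two sides exchanged. Each vertex of $G$ assigns distinct \emph{ports} from $\Z_\Delta$ to its edges, giving a new edge the smallest free port.

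Consider a group $\{w_i\}_{i\in\Z_\Delta}$ and its copy $\{w'_i\}$. Add vertices $\{y_j\}_{j\in\Z_\Delta}$ on the side opposite to the $w_i$, and vertices $\{y'_j\}_{j\in\Z_\Delta}$ on the side of the $w_i$. For each pair $(i,j)$, add the two edges $w_iy_j$ and $w'_iy'_{i+j}$ if port $j$ of $w_i$ is free. Otherwise, add the single edge $y_jy'_{i+j}$.

The resulting graph $H$ is simple and bipartite, and has $O(n+\Delta)=O(n)$ vertices. Each of $w_i$ and $w'_i$ has one edge per port of $w_i$. Each $y_j$ and each $y'_j$ has one edge per index $i$. So $H$ is $\Delta$-regular. An update of $G$ changes one edge in each of $G$ and $G'$, and three further edges for each of its two endpoints.
\end{proof}

\end{document}
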